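# Torsion and the K-Energy at Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the second term in the asymptotics of the Gram determinant of the holomorphic sections of high powers of an ample line bundle, in any dimension, for a metric whose curvature is bounded but of arbitrary sign. The answer involves the entropy of the equilibrium measure. The proof transports supertraces along a deformation to the tangent bundle, and it also extends the Bismut–Vasserot formula for analytic torsion beyond positive curvature. A convexity argument then shows that the determinants quantize Mabuchi's K-energy at every potential of finite energy.

## 1 Introduction

In this paper we shall compute the second term in Berman and Boucksom's asymptotic formula for volumes of balls of holomorphic sections [BB]. Our rescaling argument resembles the idea at the center of Higson and Yi's account [HY] of Getzler's method. If curvature is given the weight of two derivatives, then it survives the deformation of a manifold to its tangent spaces, where it twists the convolution product, and operator supertraces converge along the deformation to integrals of local quantities.

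Let $(X,\omega)$ be a compact, connected Kähler manifold of complex dimension $n$. Write $dv=\omega^n/n!$, $\mathrm{Ric}=c_1(TX,\omega)$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $L$ be an ample line bundle with a reference metric $h$ whose Chern form $\theta$ is positive, and put $V=\int\theta^n/n!$. Let $E$ be a Hermitian holomorphic vector bundle of rank $r$.

A real function $\varphi$ defines a metric $he^{-\varphi}$ with Chern form $\theta_\varphi=\theta+dd^c\varphi$, and hence an $L^2$ inner product $G_k(\varphi)$ on $H^0(X,L^k\otimes E)$. Let $d_k$ be the dimension of this space. We shall study

$$\mathcal L_k(\varphi)=-\log\det G_k(\varphi),$$

where determinants are taken relative to $G_k(0)$. When $r=1$ this is the free energy of a determinantal point process, which on the Riemann sphere is a Coulomb gas.

Three functionals enter the answer. For a smooth closed real $(1,1)$-form $\alpha$, they are

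$$\mathcal E(\varphi)=\int_0^1\!\!\int_X\varphi\,\frac{\theta_{s\varphi}^n}{n!}\,ds,\qquad
\mathcal E^\alpha(\varphi)=\int_0^1\!\!\int_X\varphi\,\frac{\alpha\wedge\theta_{s\varphi}^{n-1}}{(n-1)!}\,ds,$$

and, when $\theta_\varphi\ge0$, the entropy

$$\mathcal H(\varphi)=\int_X\log\Bigl(\frac{\theta_\varphi^n}{\omega^n}\Bigr)\frac{\theta_\varphi^n}{n!}\qquad(0\log0=0).$$

The *equilibrium potential* $P\varphi$ is the largest $\theta$-plurisubharmonic ($\theta$-psh) function below $\varphi$. Berman and Boucksom showed that the leading term of $\mathcal L_k(\varphi)$ is given by $\mathcal E(P\varphi)$.

If $\varphi$ is smooth and $\theta_\varphi>0$, the next term follows from the Bergman kernel expansion [Do, MM]. For planar Coulomb gases it is known without positivity, and at all temperatures, under regularity hypotheses on the equilibrium measure [LS, BBNY]. To our knowledge the general case has remained open. The difficulty is that $P\varphi$ need not be $C^2$, its curvature degenerates off the contact set $\{P\varphi=\varphi\}$, and that set may be very irregular. We shall assume nothing about it.

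**Theorem A.** *Suppose that $dd^c\varphi$ is bounded, as it is when $\varphi$ is smooth or $C^{1,1}$. Put $\alpha=c_1(E)+\frac r2\mathrm{Ric}$. Then*

$$\mathcal L_k(\varphi)=rk^{n+1}\mathcal E(P\varphi)+k^n\Bigl(\mathcal E^\alpha(P\varphi)+\frac r2\bigl(\mathcal H(P\varphi)-\mathcal H(0)\bigr)\Bigr)+o(k^n).$$

Rescaling enters the proof twice. In Section 2, the derivative of $\mathcal L_k$ is one end of a family of supertraces whose other end is an integral of differential forms. This reduces the problem to analytic torsion, as in [BGS]. In Section 3, it is the curvature of $L^k$ that receives the weight of two derivatives. For smooth metrics this second rescaling goes back to Bismut [Bi, BV]. We shall use it when the limiting curvature is only measurable.

After the eigenvalue estimates of Section 4, we shall prove Theorem A in Section 5, together with the following result about the torsion $\tau_k$ of $L^k\otimes E$.

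**Theorem B.** *Let $L$ be a holomorphic line bundle with a smooth metric whose Chern form $\sigma$ is semipositive. Suppose either that $L$ is ample and $E$ is arbitrary, or that $L$ is big and $E=K_X$. Then*

$$\tau_k=\frac r2\,k^n\int_X\log\Bigl(\frac{k^n\sigma^n}{\omega^n}\Bigr)\frac{\sigma^n}{n!}+o(k^n).$$

For $\sigma>0$ this is the theorem of Bismut and Vasserot [BV], refined to all orders by Finski [Fi]. Marinescu and Savale [MS] treated Riemann surfaces on which $\sigma$ vanishes to finite order. Corollary 5.3 gives the formula for an arbitrary smooth metric on an ample bundle.

Finally, take $E=K_X$ and $\omega=\theta$. Put $\mathcal J^\alpha=\mathcal E^\alpha-c_\alpha\mathcal E$, where the constant $c_\alpha$ makes $\mathcal J^\alpha$ invariant under the addition of constants. Mabuchi's K-energy and its quantization are

$$\mathcal M=\mathcal H-\mathcal J^{\mathrm{Ric}},\qquad \mathcal M_k=2\Bigl(\frac V{d_k}\mathcal L_k-k\,\mathcal E\Bigr).$$

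By Riemann–Roch, Theorem A gives $\mathcal M_k(\varphi)\to\mathcal M(\varphi)$ whenever $\theta_\varphi$ is bounded and semipositive. In Section 6 we shall use convexity to remove the boundedness.

**Theorem C.** *For every $\theta$-psh function $\varphi$ of finite energy, $\mathcal M_k(\varphi)\to\mathcal M(\varphi)$ in $(-\infty,+\infty]$.*

The first-order statement in this generality is due to Berman and Freixas i Montplet [BF]. Theorem C is the second-order refinement that their work suggests.

Throughout, $k$ is large, and $C$ denotes a constant independent of $k$.

## 2 Supertraces and Torsion

In this section we shall recall how the smoothness of a family of supertraces relates Gram determinants to torsion. Nothing here is new.

### The Family of Supertraces

Let $W$ be a Hermitian holomorphic vector bundle on $X$. On $W$-valued $(0,*)$-forms put $D=\bar\partial+\bar\partial^*$ and $\Box=D^2$, and let $N$ be multiplication by the degree.

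Since $X$ is Kähler, $\sqrt2D$ is locally a twisted spin Dirac operator. So the local index theorem applies. We state it in the form emphasized in [HY], with $t$ the square of the deformation parameter.

**2.1 Theorem** ([BGV, Chs. 2 and 4])**.** *For every smooth function $g$, the supertrace $\operatorname{Str}(ge^{-t\Box})$ extends smoothly to $t=0$, where its value is $\int_Xg\,\mathrm{Td}(TX)\,\mathrm{ch}(W)$. The extension is smooth in any smooth parameters on which the metric of $W$ depends.* ∎

Put $\Phi(t)=-\operatorname{Str}(Ne^{-t\Box})$. As $t\to0$,

$$\Phi(t)=\sum_{j=-n}^0c_jt^j+O(t).\tag{2.1}$$

**2.2 Definition.** Suppose that $W$ has no higher cohomology. Its *torsion* $\tau$ is the derivative at $z=0$ of the meromorphic continuation of $\Gamma(z)^{-1}\int_0^\infty\Phi(t)t^{z-1}dt$.

### Variation of the Metric

The *Bergman function* $B$ is the sum of the pointwise squared norms of an orthonormal basis of $H^0(X,W)$. Multiply the metric of $W$ by $e^{-sg}$, where $g$ is real, and indicate this by a subscript $s$. The Gram matrix then satisfies

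$$-\frac d{ds}\log\det G_s=\int_XgB_s\,dv.\tag{2.2}$$

**2.3 Proposition** (Compare [BGS])**.** *For smooth $g$, the coefficients in (2.1) do not depend on $s$. If $W$ has no higher cohomology, then*

$$-\log\frac{\det G_1}{\det G_0}=\int_0^1\!\!\int_Xg\,\mathrm{Td}(TX)\,\mathrm{ch}(W_s)\,ds+\tau_1-\tau_0.$$

*Proof.* The derivative of $\bar\partial^*_s$ is $[g,\bar\partial_s^*]$. Using $[N,\bar\partial]=\bar\partial$ and the supertrace property, we get

$$\partial_s\Phi_s(t)=t\operatorname{Str}\bigl(\bar\partial[g,\bar\partial_s^*]e^{-t\Box_s}\bigr)=t\,\partial_t\operatorname{Str}(ge^{-t\Box_s}).$$

By Theorem 2.1 this is $O(t)$, which proves the first assertion. It also shows that

$$\tau_1-\tau_0=\int_0^\infty(\Phi_1-\Phi_0)\frac{dt}t=\int_0^1\Bigl[\operatorname{Str}(ge^{-t\Box_s})\Bigr]_{t=0}^{t=\infty}ds.$$

The value at $t=\infty$ is (2.2), and the value at $t=0$ is given by Theorem 2.1. ∎

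Take $W=L^k\otimes E$ and $g=k\varphi$, with $L$ ample and $\varphi$ smooth. We obtain

$$\mathcal L_k(\varphi)=rk^{n+1}\mathcal E(\varphi)+k^n\mathcal E^\alpha(\varphi)+\tau_k(\varphi)-\tau_k(0)+O(k^{n-1}),\tag{2.3}$$

with $\alpha$ as in Theorem A. The error depends on $\varphi$ only through bounds for $\varphi$ and $dd^c\varphi$. No higher derivatives occur.

## 3 A Rescaled Line Bundle

In this section we shall place the bundle $L^k$ over the value $\lambda=k^{-1/2}$ of the deformation parameter in the tangent groupoid, and prove that heat traces are continuous at $\lambda=0$. Here $L$ need not be ample, nor $\theta$ positive.

### Tame Sequences

**3.1 Definition.** A uniformly bounded sequence of smooth functions $\varphi_k$ is *tame* if the forms $\theta_k=\theta+dd^c\varphi_k$ have the following properties:

(i) $|\nabla^j\theta_k|\le C_jk^{j/2}$ for every $j\ge0$.

(ii) $\theta_k\ge-Ck^{-1}\omega$.

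(iii) $\theta_k$ converges in $L^1$ to a form $\theta_\infty$.

We denote by $\Box_k$ the Laplacian of $L^k\otimes E$, where $L$ has the metric $he^{-\varphi_k}$.

The limit $\theta_\infty$ is bounded and semipositive. Let $a_1(x),\dots,a_n(x)$ be its eigenvalues relative to $\omega$.

A smooth semipositive metric gives a constant tame sequence. Further examples come from the next result, which is proved in Section 7.

**3.2 Proposition.** *Suppose that $\theta_\varphi$ is bounded and semipositive. For each $\varepsilon\in(0,1]$ there is a tame sequence with $\theta_\infty=\theta_\varphi$ and*

$$|\varphi_k-\varphi|\le C\varepsilon^2/k,\qquad|\theta_k|\le C,$$

*where $C$ is independent of $\varepsilon$.*

### Model Operators

Use the charts $Z\mapsto\exp_x(\lambda Z)$, $Z\in T_xX$, on the source fibers of the tangent groupoid. Trivialize all bundles by radial parallel transport, and put $R_x=-2\pi i\,\theta_\infty(x)$.

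**3.3 Lemma.** *Every subsequence of a tame sequence has a further subsequence along which, for almost every $x$, the connection of $L^k$ converges in $C^\infty_{\rm loc}(T_xX)$ to $d+\frac12R_x(Z,\cdot)$.*

*Proof.* Since $k\lambda^2=1$, the curvature in the chart has coefficients $-2\pi i\,\theta_k(\lambda Z)$, where $\theta_k$ is written in normal coordinates at $x$. For each $\ell$,

$$\int_X\int_{|Z|\le\ell}|\theta_k(\lambda Z)-\theta_\infty(x)|\,dZ\,dv(x)\longrightarrow0.$$

Indeed, this is clear if both forms are replaced by one continuous form $\sigma$. By Fubini's theorem the replacement costs at most $C_\ell(\|\theta_k-\sigma\|_1+\|\theta_\infty-\sigma\|_1)$, which can be made arbitrarily small for large $k$.

So along a subsequence the curvature converges to $R_x$ in $L^1_{\rm loc}$ for almost every $x$. Its $Z$-derivatives are bounded by (i), so it converges smoothly. In the radial trivialization, a connection with curvature $F$ has connection form $\int_0^1F_{sZ}(sZ,\cdot)\,ds$. The lemma follows. ∎

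At these points $\Box_k/k$ converges to the Dolbeault Laplacian of $T_xX$ with constant curvature $R_x$. Functions of this model operator compose by the twisted convolution

$$(f_1\star f_2)(Z)=\int f_1(Z-Z')f_2(Z')\,e^{\frac12R_x(Z,Z')}\,dZ',$$

which is the scalar counterpart of the product in [HY, Sec. 5]. By Mehler's formula [MM, Sec. 1.6], the model heat kernel at the origin acts on the forms $d\bar z^J\otimes E_x$, in a frame diagonalizing $\theta_\infty(x)$, by

$$p_\infty(t,x)=\prod_{j=1}^n\frac{a_j}{1-e^{-2\pi ta_j}}\;\prod_{j\in J}e^{-2\pi ta_j}.\tag{3.1}$$

When $a_j=0$ the fraction means $1/(2\pi t)$.

### Continuity of the Traces

Put $p_k(t,x)=k^{-n}e^{-t\Box_k/k}(x,x)$.

**3.4 Proposition.** *For a tame sequence there are uniformly bounded sections $b_{k,j}$ such that, for every $T$,*

$$\Bigl|p_k(t,x)-\sum_{j=-n}^0b_{k,j}(x)t^j\Bigr|\le C_Tt\qquad(0<t\le T).\tag{3.2}$$

*As $k\to\infty$, $p_k(t,\cdot)$ converges in $L^1$ to $p_\infty(t,\cdot)$, and $b_{k,j}$ converges in $L^1$ to the corresponding coefficient of $p_\infty$.*

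*Proof.* The section $p_k$ is the diagonal heat kernel for the Kähler form $k\omega$. For these metrics the injectivity radius is bounded below. By (i), all curvatures and their covariant derivatives are bounded uniformly in $k$.

Under such bounds the following facts are standard [BGV, Ch. 2; CGT]. The short-time expansion has a uniform remainder. Its coefficients are universal polynomials in the curvatures and their covariant derivatives. Finally, for some $m$, the Dirac operators satisfy the uniform elliptic estimate

$$|f(D)(x,y)|\le C\sup_\xi\,(1+\xi^2)^m|f(\xi)|.\tag{3.3}$$

This proves (3.2). By dominated convergence, it remains to prove pointwise convergence along a subsequence as in Lemma 3.3. The $b_{k,j}(x)$ converge because they are universal polynomials.

Let $f$ be a Schwartz function with compactly supported Fourier transform. By finite propagation speed, $f(D)(x,x)$ is determined by the wave equation on a fixed ball in $T_xX$. Solutions depend continuously on the coefficients, so $f(D)(x,x)$ converges to its model value. A Gaussian is a limit of such functions $f$ in the Schwartz space, and (3.3) makes this approximation uniform in $k$. ∎

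## 4 Small Eigenvalues

Proposition 3.4 does not control the contribution to the torsion of eigenvalues much smaller than $k$. In this section we shall show that there are few of them in positive degrees.

### A Counting Estimate

Fix a tame sequence. Let $\mathcal N_q(\Lambda)$ count the eigenvalues of $\Box_k$ in degree $q$ that are at most $\Lambda$. Since $\mathcal N_q(\Lambda)\le e\operatorname{Tr}e^{-\Box_k/\Lambda}$, the estimate (3.2) gives

$$\mathcal N_q(\Lambda)\le C\Lambda^n\qquad(\Lambda\ge k).\tag{4.1}$$

**4.1 Proposition.** *There is $\delta>0$ such that $\mathcal N_q(\Lambda)\le Ck^n(\Lambda/k)^\delta$ for $q\ge1$ and $1\le\Lambda\le k$.*

**4.2 Remark.** For a fixed smooth semipositive metric, Berndtsson [Bn1] proved this with the sharp exponent $\delta=q$. His result would suffice for Theorem B. For Theorem A the metric has to vary with $k$, so we give a separate argument.

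*Proof of Proposition 4.1.* In the Bochner–Kodaira formula, $\Box_k-(\nabla^{0,1})^*\nabla^{0,1}$ is the curvature operator of $L^k\otimes E\otimes K_X^{-1}$; see [MM, Sec. 1.4]. It is bounded below by (ii). Hence

$$\|\nabla^{0,1}u\|^2\le\langle\Box_ku,u\rangle+C\|u\|^2.\tag{4.2}$$

For a function $f$, the commutator $[\bar\partial^*,f]$ is minus the adjoint of exterior multiplication by $\bar\partial\bar f$. Choose finitely many $f_i$ such that the forms $\bar\partial\bar f_i$ span at every point. Then there are $(0,1)$-forms $\eta_i$, independent of $k$, with

$$N=\sum_i\eta_i\wedge[\bar\partial^*,f_i]=\sum_i[Q_i,f_i],\qquad Q_i=\eta_i\wedge\bar\partial^*.$$

The adjoint $Q_i^*$ is a contraction followed by $\bar\partial$. So by (4.2), a unit eigenform $u$ with eigenvalue $\nu$ satisfies

$$\|Q_iu\|+\|Q_i^*u\|\le C\sqrt{\nu+1}.\tag{4.3}$$

Choose an even smooth function $0\le\zeta\le1$, supported in $[-1,1]$ and equal to $1$ where $\xi^2\le\frac12$. Let $Y$ be the restriction of $\zeta(D/\sqrt\Lambda)$ to degree $q$, and let $\Pi$ be the spectral projection of $\Box_k$ in that degree for $[0,\Lambda]$. Cyclicity of the trace gives

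$$q\,\mathcal N_q(\Lambda/2)\le\operatorname{Tr}(NY)=\sum_i\operatorname{Tr}\bigl(Q_i[f_i,Y]\bigr).$$

Since $\|[f_i,e^{isD}]\|\le C|s|$, Fourier inversion shows that $\|[f_i,Y]\|\le C\Lambda^{-1/2}$. In addition,

$$[f_i,Y]=\Pi[f_i,Y]+(1-\Pi)[f_i,Y]\Pi.$$

So the $i$th trace is at most $C\Lambda^{-1/2}(\|Q_i\Pi\|_1+\|Q_i^*\Pi\|_1)$, where the norms are trace norms. By (4.3),

$$\mathcal N_q(\Lambda/2)\le C_1\Lambda^{-1/2}\sum_{\nu\le\Lambda}\sqrt{\nu+1}.$$

Fix $b\in(0,\frac12]$ with $C_1\sqrt{2b}\le\frac12$. If $b\Lambda\ge1$, then splitting the sum at $b\Lambda$ gives

$$\mathcal N_q(b\Lambda)\le\tfrac12\mathcal N_q(b\Lambda)+\sqrt2C_1\bigl(\mathcal N_q(\Lambda)-\mathcal N_q(b\Lambda)\bigr).$$

Hence $\mathcal N_q(b\Lambda)\le c\,\mathcal N_q(\Lambda)$ with a fixed $c<1$. Iterate this from $\Lambda=k$ and use (4.1). ∎

### The Lowest Eigenvalue

**4.3 Lemma.** *In positive degrees, $\Box_k\ge C^{-1}k^{-n}$ in each of the following cases:*

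(a) *$\theta>0$ and $(\varphi_k)$ is tame.*

(b) *$L$ is big, $\theta\ge0$, $\varphi_k=0$ and $E=K_X$.*

*Proof.* An eigenvalue $\nu$ in degree $q\ge1$ occurs on a $\bar\partial$-closed form $f$ of degree $q$ or $q+1$. We may assume $\nu\le1$. It suffices to solve $\bar\partial u=f$ with $\|u\|^2\le Ck^n\|f\|^2$, since then

$$\|f\|^2=\langle u,\bar\partial^*f\rangle\le\sqrt\nu\,\|u\|\,\|f\|.$$

In case (a), the metric $h^ke^{-(k-m)\varphi_k}$ has Chern form at least $m\theta-C\omega$. For a large fixed $m$, it makes $L^k\otimes E\otimes K_X^{-1}$ uniformly Nakano positive. So we can solve with $\|u\|\le C\|f\|$ in that metric [De, Ch. VIII]. It is uniformly equivalent to the given metric.

In case (b), bigness gives a quasi-psh function $\psi\le0$ with $\theta+dd^c\psi\ge c\omega$ for some $c>0$. Since $\theta\ge0$, we may multiply $\psi$ and $c$ by a small constant and assume that $e^{-\psi}$ is integrable. The $L^2$ existence theorem for the singular metric $h^ke^{-\psi}$ on the projective manifold $X$ gives a solution with

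$$\int|u|^2e^{-\psi}dv\le C\int|f|^2e^{-\psi}dv\le C\sup|f|^2.$$

By (3.2) at $t=1$, $\sup|f|^2\le Ck^n\|f\|^2$. ∎

## 5 Torsion and Determinants

In this section we shall combine the preceding results to prove Theorems A and B.

### The Torsion of a Tame Sequence

**5.1 Theorem.** *In both cases of Lemma 4.3, the torsion of $\Box_k$ is*

$$\tau_k=\frac r2k^n\int_X\log\Bigl(\frac{k^n\theta_\infty^n}{\omega^n}\Bigr)\frac{\theta_\infty^n}{n!}+o(k^n).$$

*Proof.* For a function $\Psi$ with an expansion of the form (2.1), the derivative at zero of $\Gamma(z)^{-1}\int_0^T\Psi(t)t^{z-1}dt$ is

$$Z_T(\Psi)=\int_0^T\Bigl(\Psi-\sum_{j\le0}c_jt^j\Bigr)\frac{dt}t+\sum_{j<0}\frac{c_jT^j}j+c_0(\log T+\gamma),$$

where $\gamma$ is Euler's constant. Let $\Phi_k$ be the function (2.1) for $\Box_k$, with constant term $c_0(k)$, and put $\Psi_k(t)=k^{-n}\Phi_k(t/k)$. A change of variable gives

$$\tau_k=-c_0(k)\log k+k^nZ_T(\Psi_k)+k^n\int_T^\infty\Psi_k\,\frac{dt}t.\tag{5.1}$$

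By Proposition 3.4 and (3.1), $\Psi_k$ and its coefficients converge to those of

$$\Psi_\infty(t)=r\int_X\sum_j\frac{a_j}{e^{2\pi ta_j}-1}\prod_{i\ne j}a_i\;dv.$$

In particular $k^{-n}c_0(k)\to-\frac{nr}2\int\theta_\infty^n/n!$. Because of the factor $\log k$, we need a rate of convergence here. By Proposition 2.3, $c_0(k)$ can be computed with the fixed metric $h$, so it is a polynomial in $k$. Therefore

$$c_0(k)=-\frac{nr}2k^n\int_X\frac{\theta_\infty^n}{n!}+O(k^{n-1}).$$

Next, $Z_T(\Psi_k)\to Z_T(\Psi_\infty)$ by (3.2) and dominated convergence. For $a>0$,

$$\frac1{\Gamma(z)}\int_0^\infty\frac{a\,t^{z-1}}{e^{2\pi ta}-1}\,dt=a(2\pi a)^{-z}\zeta_{\rm Riemann}(z),$$

and the derivative at zero is $\frac12a\log a$. Since $a/(e^{2\pi ta}-1)\le1/(2\pi t)$, replacing the upper limit by $T$ changes the derivative by at most $1/(2\pi T)$. The same holds for $a=0$. Thus

$$Z_T(\Psi_\infty)=\frac r2\int_Xa_1\cdots a_n\log(a_1\cdots a_n)\,dv+O(1/T).$$

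For the last term in (5.1), let $q\ge1$ and $T\ge1$. Then

$$\int_T^\infty\operatorname{Tr}_qe^{-t\Box_k/k}\,\frac{dt}t=\int_0^\infty\mathcal N_q(\Lambda)\,e^{-T\Lambda/k}\,\frac{d\Lambda}\Lambda.$$

The range $\Lambda\le1$ contributes $O(k^{n-\delta}\log k)$, by Lemma 4.3 and Proposition 4.1. The range $1\le\Lambda\le k$ contributes $O(k^nT^{-\delta})$. The rest contributes $O(k^nT^{-n})$, by (4.1). Now let $k\to\infty$ and then $T\to\infty$. ∎

Theorem B is the case of a constant sequence.

### Bounded Semipositive Curvature

From now on $\theta>0$. The functional $\mathcal L_k$ is increasing, and $\mathcal L_k(\varphi+c)=\mathcal L_k(\varphi)+kd_kc$. It is concave on line segments by Hölder's inequality, because $\det G_k(\varphi)$ is the integral of $e^{-k\sum\varphi(x_i)}$ against a positive measure on $X^{d_k}$.

*Proof of Theorem A when $\theta_\varphi\ge0$.* Take the sequence of Proposition 3.2. The properties just stated give

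$$\mathcal L_k(\varphi)=\mathcal L_k(\varphi_k)+O(\varepsilon^2k^n).$$

The derivative of $\mathcal E$ at $u$ is $\theta_u^n/n!$, which is bounded along the segment from $\varphi$ to $\varphi_k$. So $\mathcal E(\varphi_k)=\mathcal E(\varphi)+O(\varepsilon^2/k)$, and likewise for $\mathcal E^\alpha$. Theorem 5.1 gives

$$\tau_k(\varphi_k)-\tau_k(0)=\tfrac r2k^n\bigl(\mathcal H(\varphi)-\mathcal H(0)\bigr)+o(k^n).$$

Insert these in (2.3), applied to $\varphi_k$. We obtain the required formula with an additional error $O(\varepsilon^2k^n)$, whose constant is independent of $\varepsilon$. Let $\varepsilon\to0$. ∎

### Passage to Equilibrium

We shall use two facts about envelopes. If $dd^c\varphi$ is bounded, then so is $dd^cP\varphi$; see [Be1, Be2, DR]. In addition, the measure $\theta_{P\varphi}^n$ is carried by the contact set [BB]. By the first fact, the following result completes the proof of Theorem A.

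**5.2 Proposition.** *If $dd^c\varphi$ is bounded, then $\mathcal L_k(\varphi)-\mathcal L_k(P\varphi)=o(k^n)$.*

*Proof.* Put $u=\varphi-P\varphi\ge0$ and $\psi_s=P\varphi+su$ for $0\le s\le1$. Then $P\psi_s=P\varphi$. Let $B_{k,s}$ be the Bergman function for $\psi_s$. Arguing as in [Be1], we first show that

$$B_{k,s}\le Ck^ne^{-ksu}.\tag{5.2}$$

Let $f$ be a holomorphic section of norm one for $\psi_s$, and let $|f|$ be its pointwise norm in the reference metric. In a chart centered at any given point, $\log|f|^2-k\psi_s+Ck|z|^2$ is psh. The mean value inequality on a ball of radius $k^{-1/2}$ gives $|f|^2\le Ck^ne^{k\psi_s}$.

For a fixed large $m$, the function $\log|f|^2$ is $(k+m)\theta$-psh. Since $\psi_s$ is uniformly bounded, the $\theta$-psh function $(k+m)^{-1}\log(|f|^2/Ck^n)$ lies below $\psi_s$ once $C$ is increased. It therefore lies below $P\varphi$. This gives $|f|^2\le Ck^ne^{kP\varphi}$, and (5.2) follows.

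Next we show that

$$k^{-n}\int_XuB_{k,0}\,dv\longrightarrow0.\tag{5.3}$$

Apply Proposition 3.2 to $P\varphi$ with $\varepsilon=1$. This changes the metric of $L^k$, and hence its Bergman function, by a bounded factor. The Bergman function is at most the pointwise trace of the heat kernel in degree zero. So by Proposition 3.4, for every $t$ the upper limit in (5.3) is at most

$$C\int_Xu\prod_j\frac{a_j}{1-e^{-2\pi ta_j}}\,dv,$$

with $C$ independent of $t$. As $t\to\infty$ this tends to $C\int u\,\theta_{P\varphi}^n/n!=0$.

Now fix $A>0$ and integrate (2.2), using concavity for $s\le A/k$ and (5.2) for $s\ge A/k$. We get

$$0\le\mathcal L_k(\varphi)-\mathcal L_k(P\varphi)\le A\int_XuB_{k,0}\,dv+Ck^n\int_{\{u>0\}}e^{-Au}\,dv.$$

Divide by $k^n$, and let $k\to\infty$ and then $A\to\infty$. ∎

Combining Theorem A with (2.3), and with Theorem B for the reference metric, gives the torsion of an arbitrary metric.

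**5.3 Corollary.** *For every smooth $\varphi$,*

$$\begin{aligned}\tau_k(\varphi)={}&rk^{n+1}\bigl(\mathcal E(P\varphi)-\mathcal E(\varphi)\bigr)+\tfrac{nr}2Vk^n\log k\\&+k^n\bigl(\mathcal E^\alpha(P\varphi)-\mathcal E^\alpha(\varphi)+\tfrac r2\mathcal H(P\varphi)\bigr)+o(k^n).\qquad∎\end{aligned}$$

## 6 Potentials of Finite Energy

In this section we shall prove Theorem C. So $E=K_X$ and $\omega=\theta$. Rescaling is now needed only at smooth potentials, and two convexity arguments carry the information from there to singular ones.

### Preliminaries

Write $\mu_u=\theta_u^n/n!$, so that $\mu_0=dv$. Call $u$ a *Kähler potential* if it is smooth and $\theta_u>0$. We regard derivatives of functionals as measures. We shall use the following known results.

**(F1)** ([BBGZ, BDL, Da].) A $\theta$-psh function $\varphi$ has *finite energy* if the monotone extension of $\mathcal E$ is finite at $\varphi$. Then $e^{-k\varphi}$ is integrable, $\mu_\varphi$ has mass $V$, and $\varphi\in L^1(\mu_\varphi)$. One sets $\mathcal H(\varphi)=+\infty$ if $\mu_\varphi$ is not absolutely continuous. For $u$ of finite energy and $g$ continuous,

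$$\mathcal E(u)-\mathcal E(\varphi)\le\int(u-\varphi)\mu_\varphi,\qquad\frac d{dt}\Big|_{t=0}\mathcal E\bigl(P(\varphi+tg)\bigr)=\int g\,\mu_\varphi.$$

**(F2)** ([BDL, Da].) The potentials of finite energy carry a metric $d_1$ for which $\mathcal E$ and $\mathcal E^\alpha$ are continuous, and $d_1(u,v)=\mathcal E(u)-\mathcal E(v)$ when $v\le u$. Each such potential is the decreasing limit, and the $d_1$-limit, of a sequence of Kähler potentials. Two Kähler potentials are joined by a $C^1$ weak geodesic $u_t$, and their distance is $\int|\dot u_0|\mu_{u_0}$.

**(F3)** ([Bn2, BDL].) Along these geodesics $\mathcal L_k$ is convex, $\mathcal E$ is affine, and $\mathcal E^\chi$ is convex if $\chi\ge0$. Along smooth subgeodesics, meaning paths for which $u_{\operatorname{Re}t}(x)$ is $\theta$-psh in $(t,x)$, both $\mathcal E$ and these $\mathcal E^\chi$ are convex.

**(F4)** (The Bergman kernel expansion, [MM, Ch. 4].) At a Kähler potential $\psi$, in every $C^j$-norm,

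$$\frac V{d_k}B_k\,dv=\mu_\psi+\frac1{2k}\,d\mathcal M_\psi+O(k^{-2}).$$

We shall also use two identities, for $v$ smooth and $\psi$ a Kähler potential:

$$\mathcal J^{\theta_v}(u)=\mathcal E(u)-\int(u-v)\mu_u-\int v\,\mu_0,\qquad d\mathcal H_\psi=dd^c\log\frac{\mu_\psi}{\mu_0}\wedge\frac{\theta_\psi^{n-1}}{(n-1)!}.\tag{6.1}$$

Both are checked by differentiation, and the first extends to finite energy by decreasing approximation.

Fix $\varphi$ of finite energy and Kähler potentials $\varphi_j\downarrow\varphi$. Fix $m>0$ with $-m\theta\le\mathrm{Ric}\le m\theta$, and put $\kappa=\mathrm{Ric}+m\theta\ge0$.

### Critical Pairs

**6.1 Definition.** A *critical pair* $(\psi,\chi)$ consists of a smooth closed form $\chi\ge2\kappa$ and a Kähler potential $\psi$ that is critical for $\mathcal M+\mathcal J^\chi$. Its *value* is

$$\operatorname{val}(\psi,\chi)=\mathcal M(\psi)+\mathcal J^\chi(\psi)-\mathcal J^\chi(\varphi).$$

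The proof of the next lemma uses Berman's approximation by Monge–Ampère equations [Be2], which Darvas and Zhang have also applied to the K-energy [DZ].

**6.2 Lemma.** *The supremum of the values of all critical pairs is at least $\mathcal M(\varphi)$.*

*Proof.* Let $\beta>3m$, and put

$$v=(1-3m/\beta)\varphi_j,\qquad\chi=\mathrm{Ric}+\beta\theta_v\ge\mathrm{Ric}+3m\theta\ge2\kappa.$$

By the Aubin–Yau theorem there is a Kähler potential $\psi$ with $\mu_\psi=e^{\beta(\psi-v)}\mu_0$. By (6.1), it is critical for $\mathcal M+\mathcal J^\chi=\mathcal H+\beta\mathcal J^{\theta_v}$, and

$$\operatorname{val}(\psi,\chi)+\mathcal J^{\mathrm{Ric}}(\varphi)=\beta\bigl(\mathcal E(\psi)-\mathcal E(\varphi)\bigr)+\beta\int(\varphi-v)\mu_\varphi.\tag{6.2}$$

For $u$ of finite energy, (F1) and the inequality $y\le e^y-1$ give

$$\beta\bigl(\mathcal E(u)-\mathcal E(\psi)\bigr)\le\int e^{\beta(u-v)}\mu_0-V.$$

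Take $u=P(\varphi+g/\beta)$ with $g$ continuous. Then (6.2) is at least

$$\beta\bigl(\mathcal E(u)-\mathcal E(\varphi)\bigr)+\int\beta(\varphi-v)\mu_\varphi-\int e^{g+\beta(\varphi-v)}\mu_0+V.$$

As $j\to\infty$, the function $\beta(\varphi-v)$ stays bounded above and tends to $3m\varphi$, almost everywhere and in $L^1(\mu_\varphi)$. Letting $\beta\to\infty$ afterwards and using (F1), we obtain the limit

$$\int(g+3m\varphi)\mu_\varphi-\int e^{g+3m\varphi}\mu_0+V.$$

Its supremum over $g$ is $\mathcal H(\varphi)$, by the variational formula for entropy relative to $e^{3m\varphi}\mu_0$. ∎

### The Lower Bound

**6.3 Proposition.** *For every critical pair, $\liminf\mathcal M_k(\varphi)\ge\operatorname{val}(\psi,\chi)$.*

*Proof.* By (F3), $\mathcal M_k+\mathcal J^\chi$ is convex along the geodesic from $\psi$ to $\varphi_j$. By (F4), its derivative at $\psi$ is $O(1/k)\mu_\psi$. So (F2) gives

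$$(\mathcal M_k+\mathcal J^\chi)(\varphi_j)\ge(\mathcal M_k+\mathcal J^\chi)(\psi)-Ck^{-1}d_1(\psi,\varphi_j).$$

Let $j\to\infty$. Then let $k\to\infty$, using Theorem A at $\psi$. ∎

### The Upper Bound

Here we use a twisted form of the balancing energy in Donaldson's work [Do].

**6.4 Proposition.** *If $\mathcal M(\varphi)$ is finite, then for every critical pair,*

$$\limsup\mathcal M_k(\varphi)\le2\mathcal M(\varphi)-\operatorname{val}(\psi,\chi).$$

*Proof.* Adding a constant to $\psi$, we may assume $\varphi\le\psi$. Put $k'=k+m$ and $\chi'=\frac12\chi-\kappa\ge0$, and note that

$$\mathcal H+m\mathcal J^\theta+\mathcal J^{\chi'}=\mathcal M+\tfrac12\mathcal J^\chi.\tag{6.3}$$

For an inner product $H$ on $H^0(X,L^k\otimes K_X)$ with orthonormal basis $(s_i)$, define

$$w(H)=\frac1{k'}\log\Bigl(\frac V{d_k}\sum|s_i|^2\Bigr),\qquad F_k(H)=(k'\mathcal E+\mathcal J^{\chi'})(w(H))+\frac V{d_k}\log\det H.$$

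The function $w(H)$ is smooth, and it is $\theta$-psh because $k\theta-\mathrm{Ric}\le k'\theta$. If $H_t$ has orthonormal basis $e^{t\ell_i/2}s_i$, then $w(H_t)$ is likewise a subgeodesic. By (F3), $F_k(H_t)$ is convex once $k'\ge c_{\chi'}$.

For $u$ of finite energy and $w=w(G_k(u))$, the definitions give

$$\tfrac12\mathcal M_k(u)+F_k(G_k(u))=k'\bigl(\mathcal E(w)-\mathcal E(u)\bigr)+m\mathcal E(u)+\mathcal J^{\chi'}(w).\tag{6.4}$$

Consider first $u=\psi$. By (F4),

$$w=\psi+k^{-1}\bigl(\log(\mu_\psi/\mu_0)-m\psi\bigr)+O(k^{-2})$$

in $C^2$. By (6.1) and (6.3), the right side of (6.4) tends to $(\mathcal M+\frac12\mathcal J^\chi)(\psi)$. Hence

$$F_k(G_k(\psi))\to\tfrac12(\mathcal M+\mathcal J^\chi)(\psi).\tag{6.5}$$

The same expansion, together with criticality and (F4), gives

$$\mu_w+\frac1{k'}d\mathcal J^{\chi'}_w=\mu_\psi+\frac1k\,d\bigl(\mathcal M+\tfrac12\mathcal J^\chi\bigr)_\psi+O(k^{-2})=\bigl(1+O(k^{-2})\bigr)\frac V{d_k}B_k\,dv.\tag{6.6}$$

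Now take the path with $H_0=G_k(\psi)$ and $H_1=G_k(\varphi)$. Since $\varphi\le\psi$, the $\ell_i$ all have the same sign. So

$$\sum|\ell_i|=\mathcal L_k(\psi)-\mathcal L_k(\varphi)\le Ckd_k,$$

where the inequality follows from Proposition 6.3. The initial derivative of $F_k(H_t)$ is

$$\int\frac{\sum\ell_i|s_i|^2}{\sum|s_i|^2}\Bigl(\mu_w+\frac1{k'}d\mathcal J^{\chi'}_w\Bigr)-\frac V{d_k}\sum\ell_i.$$

This expression vanishes if the measure is replaced by $(V/d_k)B_k\,dv$. By (6.6) it is therefore $O(k^{-2}d_k^{-1}\sum|\ell_i|)=O(1/k)$. Convexity and (6.5) yield

$$\liminf F_k(G_k(\varphi))\ge\tfrac12(\mathcal M+\mathcal J^\chi)(\psi).\tag{6.7}$$

Put $w_k=w(G_k(\varphi))$. We claim that $d_1(w_k,\varphi)\to0$. For fixed $j$ and large $k$,

$$w_k\le w(G_k(\varphi_j))\le\varphi_j+1/j.$$

In particular $\mathcal E^{\chi'}(w_k)\le C$. Then (6.7) and Proposition 6.3 give

$$(k'-c_{\chi'})\mathcal E(w_k)\ge\frac V{d_k}\mathcal L_k(\varphi)-C\ge k\,\mathcal E(\varphi)-C,$$

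so $\liminf\mathcal E(w_k)\ge\mathcal E(\varphi)$. By (F2),

$$\limsup d_1(w_k,\varphi)\le2\bigl(\mathcal E(\varphi_j+1/j)-\mathcal E(\varphi)\bigr),$$

and the claim follows on letting $j\to\infty$.

Finally, $e^{k'w_k-k\varphi}\mu_0$ has mass $V$. By (F1) and Jensen's inequality,

$$k'\bigl(\mathcal E(w_k)-\mathcal E(\varphi)\bigr)\le\int(k'w_k-k'\varphi)\mu_\varphi\le\mathcal H(\varphi)-m\int\varphi\,\mu_\varphi.$$

By the claim, (6.1) and (6.3), the right side of (6.4) at $u=\varphi$ has upper limit at most $(\mathcal M+\frac12\mathcal J^\chi)(\varphi)$. Subtract (6.7) and multiply by two. ∎

*Proof of Theorem C.* Lemma 6.2 and Proposition 6.3 give $\liminf\mathcal M_k(\varphi)\ge\mathcal M(\varphi)$, which settles the case $\mathcal M(\varphi)=+\infty$. In the finite case, Lemma 6.2 and Proposition 6.4 give $\limsup\mathcal M_k(\varphi)\le\mathcal M(\varphi)$. ∎

### Final Comments

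Some hypothesis beyond semipositivity is needed in Theorem B. On an elliptic curve, the torsion of a flat line bundle diverges as the bundle approaches the trivial one. So $\tau_k/k$ is unbounded for a non-torsion flat bundle whose powers approach the trivial bundle sufficiently fast along a subsequence.

Our argument gives no rate for the error in Theorem A, because Lemma 3.3 gives none. Further terms should depend on the geometry of the contact set.

## 7 Appendix. Regularization

Here we prove Proposition 3.2. We glue local convolutions with a regularized maximum, as in Richberg's method; compare [De, Ch. I, §5]. It suffices to construct, for small $\rho$, smooth functions $\varphi^\rho$ such that

$$|\varphi^\rho-\varphi|\le C\rho^2,\qquad\theta+dd^c\varphi^\rho\ge-C\rho^2\omega,\qquad|\nabla^jdd^c\varphi^\rho|\le C_j\rho^{-j},\tag{7.1}$$

and $dd^c\varphi^\rho\to dd^c\varphi$ in $L^1$. We then take $\rho=\varepsilon k^{-1/2}$.

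Let $\eta\ge0$ be a radial mollifier on $\mathbb C^n$, and write $f_\rho=\rho^{-2n}f(\cdot/\rho)$. By Newton's theorem $\eta-\delta_0=\Delta K$, where $K$ is compactly supported and $K$ and $\nabla K$ are integrable. In a holomorphic chart,

$$\varphi*\eta_\rho-\varphi=\rho^2K_\rho*\Delta\varphi.$$

Since $\Delta\varphi$ is bounded, this is at most $C_1\rho^2$ in absolute value. Its gradient divided by $\rho$ is $(\nabla K)_\rho*\Delta\varphi$. The latter is bounded, and it tends to zero in $L^1_{\rm loc}$ because $\int\nabla K=0$.

Moreover

$$\theta+dd^c(\varphi*\eta_\rho)=\theta_\varphi*\eta_\rho+(\theta-\theta*\eta_\rho),$$

and the last term is $O(\rho^2)$. So $\varphi*\eta_\rho$ has all the required properties locally.

Cover $X$ by finitely many open sets $U_i$, each relatively compact in a chart. Choose $\xi_i\in C_c^\infty(U_i)$ with $0\le\xi_i\le1$ so that the interiors of the sets $\{\xi_i=1\}$ cover $X$. Near $\overline U_i$ put

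$$u_i=\varphi*\eta_\rho+(2C_1+3)\rho^2\xi_i,$$

using convolution in the $i$th chart. These functions still have the required properties.

On overlaps put $w_{il}=\rho^{-2}(u_i-u_l)$. This is bounded, and $\nabla^jdd^cw_{il}=O(\rho^{-2-j})$. Interior elliptic estimates on balls of radius $\rho$ give $\nabla^jw_{il}=O(\rho^{-j})$. By the gradient computation above, $\rho\nabla w_{il}\to0$ in $L^1$.

Let $M$ be the maximum function convolved, in each variable, with an even mollifier supported in $[-1,1]$. It is smooth, convex and nondecreasing, and it commutes with adding the same constant to all variables. Its derivatives are bounded and depend only on differences of variables. A variable that is more than $2$ below another can be omitted. Define

$$\varphi^\rho(x)=\rho^2M\bigl(\rho^{-2}u_i(x):x\in U_i\bigr).$$

Near $\partial U_i$ some $u_l$ exceeds $u_i$ by at least $3\rho^2$, so $\varphi^\rho$ is smooth. The first estimate in (7.1) is clear. Locally, fixing one index $0$,

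$$dd^c\varphi^\rho=\sum_iM_i\,dd^cu_i+\frac{\sqrt{-1}}{2\pi}\,\rho^2\sum_{i,l}M_{il}\,\partial w_{i0}\wedge\bar\partial w_{l0},$$

where subscripts on $M$ denote derivatives. The first sum is a convex combination. The second term is semipositive and tends to zero in $L^1$. This proves the second estimate in (7.1) and the $L^1$ convergence. The third estimate follows from the chain rule and the bounds on $w_{il}$. ∎
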